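\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\G}{\mathcal G}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Freeness and free complements]{Freeness and free complements for amenable subalgebras of free group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A dual pair for a frame representation of a free group amounts to a system of free generators for its commutant, which is a free group factor. We ask which generators can be prescribed, and solve two problems of Popa. We prove his weak free complementation conjecture: every amenable subalgebra of a free group factor is freely independent from a copy of $L(\F_\infty)$. In fact, any sequence of subalgebras of finite $1$-bounded entropy can be put in free position by unitary conjugations. On the other hand, the free complementation problem has a negative answer: every free group factor contains an abelian subalgebra which is maximal amenable and has no free complement.
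\end{abstract}
\maketitle

\section{Introduction}

The duality principle of Dutkay, Han and Larson \cite{DHL} turns a question about frames into a question about generators of $\rm II_1$ factors. We take up this question for free groups, where it leads to two problems of Popa on the position of amenable subalgebras. We first recall the setting.

A unitary representation $\pi$ of a countable group $G$ is a {\it frame representation} if some orbit $\{\pi(g)\xi\}_{g\in G}$ is a frame for the whole space. Such a $\xi$ is a {\it complete frame vector}. Up to equivalence, $\pi$ is the restriction of the left regular representation $\lambda$ to the range of a projection $p\in\lambda(G)'$. A second representation $\sigma$ of $G$ forms a {\it dual pair} with $\pi$ if $\sigma(G)''=\pi(G)'$, some $\sigma$-orbit is a Riesz sequence, and some complete frame vector for $\pi$ has a Bessel $\sigma$-orbit. In that case the complete frame vectors for $\pi$ are exactly the vectors whose $\sigma$-orbits are Riesz sequences. For an ICC group, $\sigma$ exists if and only if $p\lambda(G)'p\simeq\lambda(G)'$ \cite{DHL}.

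For the free groups $\F_n$, this tied the existence of dual pairs to the free group factor problem. That problem was recently solved by OpenAI \cite{OAI} (see also \cite{Sh3}): the factors $L(\F_n)$, $2\le n\le\infty$, and all their nonzero corners are isomorphic. So dual pairs for $\F_n$ always exist, and choosing one means choosing free Haar unitaries which generate $\pi(\F_n)'$. It is natural to ask which unitaries can be prescribed in advance.

A von Neumann subalgebra $N\subset M$ is {\it freely complemented} if $M=N*Q$ for some subalgebra $Q$. By \cite{Po1}, a freely complemented diffuse amenable subalgebra of $L(\F_n)$ is maximal amenable. Popa asked about the converse, and conjectured that a weak form of it holds (see \cite{Po4,BDH}).
\medskip

\noindent{\bf Problem 1} (free complementation). {\it Is every maximal amenable subalgebra of $L(\F_n)$ freely complemented?}
\medskip

\noindent{\bf Problem 2} (weak free complementation conjecture). {\it Given an amenable subalgebra $N\subset L(\F_n)$, is there a Haar unitary in $L(\F_n)$ which is free from $N$?}
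\medskip

The solution of the Peterson--Thom conjecture \cite{Ha2,BC,BoC} showed that maximal amenable subalgebras share several properties of freely complemented ones, including amenable absorption and coarseness \cite{HJKE}. Shlyakhtenko \cite{Sh2} proved that the commutator of the generators of $\F_2$ generates a freely complemented subalgebra. As for Problem 2, a free Haar unitary always exists in the ultrapower \cite{Po2}. Boschert, Davis and Hiatt \cite{BDH} found one inside $L(\F_n)$ for the previously known maximal amenable abelian subalgebras, such as the radial one. To our knowledge both problems have remained open.
\smallskip

{\bf Notations.} All von Neumann algebras carry a faithful normal tracial state $\tau$, and all inclusions are unital and trace preserving. We write $E_N$ for the conditional expectation onto $N$, $\tr$ for the normalized matrix trace, and $\omega$ for a free ultrafilter on $\mathbb N$. A self-adjoint element is {\it uniform} if its distribution is Lebesgue measure on $[0,1]$.
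\smallskip

We use the $1$-bounded entropy of Jung and Hayes \cite{Ju,Ha1,HJNS}. Let $N\subset M$ be diffuse, fix a uniform $a\in N$, and put $A_n=\operatorname{diag}(1/n,2/n,\dots,1)$. Let $x$ and $y$ be finite tuples of self-adjoint contractions in $N$ and $M$, respectively, and let $\mathcal O$ be a weak$^*$ neighborhood of the joint law of $(a,x,y)$. Denote by $\Gamma_n(x:y;\mathcal O)$ the set of tuples $X$ of self-adjoint $n\times n$ contractions for which $(A_n,X,Y)$ has law in $\mathcal O$ for some tuple $Y$ of such matrices. If $K_\varepsilon$ denotes the $\varepsilon$-covering number for $\|\cdot\|_2$, then
\begin{equation}\label{entropy}
h(N:M)=\sup_{x,\varepsilon}\ \inf_{y,\mathcal O}\ \limsup_{n\to\infty}\ \frac1{n^2}\log K_\varepsilon\big(\Gamma_n(x:y;\mathcal O)\big).
\end{equation}
This does not depend on $a$, and $h(N:M)\le0$ when $N$ is amenable.

Our first theorem answers Problem 2 affirmatively, in a stronger form.

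\begin{theo}\label{thm-free}
Let $M=P*L(\F_\infty)$, where $P$ has separable predual and embeds into a matrix ultraproduct. For example, $M$ may be any free group factor. Let $N_1,N_2,\dots$ be subalgebras of $M$, each of which is either amenable, or diffuse with $h(N_i:M)<\infty$. Then

(i) there are unitaries $u_i\in M$ such that the algebras $u_iN_iu_i^*$, $i\ge1$, are freely independent;

(ii) each $N_i$ is freely independent from a subfactor of $M$ isomorphic to $L(\F_\infty)$.
\end{theo}

Our second theorem answers Problem 1 negatively, already for abelian subalgebras.

\begin{theo}\label{thm-counter}
For $2\le n\le\infty$, the factor $L(\F_n)$ contains an abelian subalgebra $\A$ such that

(i) $\A$ is maximal amenable;

(ii) $\A$ is not freely complemented. Moreover, no embedding of $L(\F_n)$ into a free product $B*L(\F_\infty)$, with $B$ amenable, maps $\A$ into $B$.
\end{theo}

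For $n=\infty$ the proofs of both theorems are independent of \cite{OAI}. For finite $n$ we use the isomorphism $L(\F_n)\simeq L(\F_\infty)$ proved there.

To return to frames, let $\pi$ be a nonzero frame representation of $\F_n$. Call a unitary representation $\sigma$ of a countable group $\Lambda$ in $\pi(\F_n)'$ {\it regular} if $\tau(\sigma(g))=0$ for $g\ne e$. Such a representation retains one half of the duality principle: every complete frame vector for $\pi$ has a Riesz $\sigma$-orbit.

\begin{coro}\label{cor-dual}
Let $\pi$ be a nonzero frame representation of $\F_n$, $2\le n\le\infty$, and let $g_1$ be a free generator of $\F_n$.

(i) Every regular representation of an amenable group $\Lambda$ in $\pi(\F_n)'$ extends to a regular representation of $\Lambda*\F_\infty$.

(ii) There is a Haar unitary $u$ which generates a maximal amenable subalgebra of $\pi(\F_n)'$, and such that no dual pair $(\pi,\sigma)$ has $\sigma(g_1)=u$.
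\end{coro}

Theorem \ref{thm-free} is proved in section 2. We show that a suitable conjugate of $N$ carries only a finite amount of information about a given free Brownian motion. Subtracting the resulting drift produces an exactly free element. This is modeled on the innovation process of filtering theory \cite{FKK} and on F\"ollmer's entropy formula \cite{Fo}. A free version of L\'evy's characterization of Brownian motion appears in \cite{BCG}; we prove the variant we need. Our use of random matrix models follows the approach of \cite{HJNS,Ha2}.

Theorem \ref{thm-counter} and Corollary \ref{cor-dual} are proved in section 3. The example is built from the small-bias sets of \cite{AGHP}, and free complementation is excluded by Popa's deformation and spectral gap argument \cite{Po3}. It was suggested by Ornstein's factors of Bernoulli shifts which do not split off \cite{Or}.

\section{The Freeness Theorem}

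Throughout this section we write
$$
M=P*W^*(S_t:t\ge0)*W^*(c_1,c_2,\dots).
$$
Here $S_t=s(1_{[0,t]})$ is a free Brownian motion, where $s(\cdot)$ is Voiculescu's free Gaussian functor on $L^2(\mathbb R_+)$, and the $c_m$ are free circular elements with $\|c_m\|_2=1$. After moving one generator of $L(\F_\infty)$ into $P$, we may assume that $P$ contains a uniform element $a_0$. Put
$$
M^{(m)}=P\vee W^*(S_t:t\geq 0)\vee W^*(c_1,\dots,c_m).
$$

The first lemma hides any sequence of uniform elements in a small perturbation of the $c_m$.

\begin{lem}\label{lem-hide}
Let $a_1,a_2,\dots$ be uniform elements of $M$. There are $b_m\in M^{(m-1)}$ with $\sum_m\|b_m\|^2\le1$ such that every $a_i$ is unitarily conjugate in $M$ to an element of
$$
\ZZ=P\vee W^*(c_m+b_m:m\ge1).
$$
\end{lem}

\begin{proof}
Let $p^i_{k,j}$ be the spectral projection of $a_i$ for $[j2^{-k},(j+1)2^{-k})$. Since $M$ is a $\rm II_1$ factor, there are unitaries $U_{i,k}$ with $U_{i,0}=1$ and $U_{i,k}p^0_{k,j}U_{i,k}^*=p^i_{k,j}$ for all $j$. Then $U_{i,k}a_0U_{i,k}^*\to a_i$ in norm as $k\to\infty$. The unitary $v_{i,k}=U_{i,k-1}^*U_{i,k}$ is fixed by the conditional expectation
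$$
\Phi_k(x)=\sum_j p^0_{k-1,j}\,x\,p^0_{k-1,j}.
$$
On the other hand, freeness gives $\|\Phi_k(c_m)\|_2=2^{-(k-1)/2}$ for every $m$.

For $i,k\ge1$ put $\lambda_{i,k}=2^{i+k/4}$. Choose distinct indices $m=m(i,k)$, so large that $\|E_{M^{(m-1)}}(v_{i,k})-v_{i,k}\|_2\le2^{-k}$, and set
$$
b_{m}=\lambda_{i,k}^{-1}E_{M^{(m-1)}}(v_{i,k}).
$$
For the remaining indices set $b_m=0$. Then $\sum_m\|b_m\|^2\le\sum_{i,k}\lambda_{i,k}^{-2}<1$.

Now fix $i$ and drop it from the notation for $U$, $v$, $\lambda$ and $m$. The element $z_k=\lambda_k\Phi_k(c_{m(k)}+b_{m(k)})$ belongs to $\ZZ$, and
$$
\|z_k-v_k\|_2\le2^{-k}+\lambda_k2^{-(k-1)/2}.
$$
These bounds are summable in $k$. Choose a unitary $v_k'\in\ZZ$ with $z_k=v_k'|z_k|$. It is a closest unitary to $z_k$ in $\|\cdot\|_2$, so $\|v_k'-v_k\|_2\le2\|z_k-v_k\|_2$.

Put $V_k=v_1'\cdots v_k'\in\ZZ$ and $w_k=V_kU_k^*$. Since $w_k-w_{k-1}=V_{k-1}(v_k'-v_k)U_k^*$, the $w_k$ converge in $\|\cdot\|_2$ to a unitary $w$. Finally,
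$$
wa_iw^*=\lim_k w_kU_ka_0U_k^*w_k^*=\lim_kV_ka_0V_k^*\in\ZZ. \qedhere
$$
\end{proof}

\begin{defi}
Let $N\subset M$ be a subalgebra, and put $\G_t=N\vee W^*(S_r:r\le t)$. A {\it simple process} is a finite sum $p=\sum_lp_l1_{(t_l,t_{l+1}]}$, where $0\le t_0<t_1<\cdots$ and $p_l=p_l^*\in\G_{t_l}$. The {\it information} of $N$ is $I(N)=\sup_pJ(p)$, where
$$
J(p)=\sum_l\Big(\tau\big(p_l(S_{t_{l+1}}-S_{t_l})\big)-\tfrac12(t_{l+1}-t_l)\|p_l\|_2^2\Big).
$$
\end{defi}

The increments of $S$ need not be free from $N$. However, short increments are nearly free from any fixed elements.

\begin{lem}\label{lem-quad}
Let $K$ be a $\|\cdot\|_2$-compact subset of a free product $M_0*W^*(S_t:t\ge0)$, and write $\Delta S=S_{t+\delta}-S_t$. As $\delta\to0$,
$$
\tau(x\,\Delta S\,y\,\Delta S)=\delta\,\tau(x)\tau(y)+o(\delta),
$$
uniformly for $t\ge0$ and $x,y\in K$.
\end{lem}

\begin{proof}
We have $\Delta S=\sqrt\delta\,s(\xi)$ for the unit vector $\xi=\delta^{-1/2}1_{[t,t+\delta]}$, and $|\tau(xs(\xi)ys(\xi))|\le4\|x\|_2\|y\|_2$. So it suffices to treat fixed $x,y$ in the algebra generated by $M_0$ and finitely many $s(\eta_1),\dots,s(\eta_d)$. Uniformly in $t$, the vector $\xi$ is within $o(1)$ of a unit vector $\xi'$ orthogonal to all the $\eta_j$. Then $s(\xi')$ is free from $\{x,y\}$, and $\tau(xs(\xi')ys(\xi'))=\tau(x)\tau(y)$.
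\end{proof}

We divide the rest of the argument into two propositions.

\begin{prop}\label{prop-innov}
If $I(N)<\infty$, then for every $r\ge0$ there is a standard semicircular element of $\G_{r+1}$ which is free from $\G_r$.
\end{prop}

\begin{proof}
Replacing $p$ by its real multiples shows that the linear functional $p\mapsto\sum_l\tau(p_l(S_{t_{l+1}}-S_{t_l}))$ has norm at most $\sqrt{2I(N)}$ for the norm of $L^2(\mathbb R_+;L^2(M))$. It is therefore represented by a self-adjoint $\beta$ in the closure of the simple processes. Put
$$
Y_t=S_t-\int_0^t\beta_u\,du.
$$
Then $Y_t$ is a self-adjoint element of $L^2(\G_t)$, it depends continuously on $t$, and
\begin{equation}\label{mart}
\tau\big(x(Y_{t'}-Y_t)\big)=0\qquad(x\in\G_t,\ t'>t).
\end{equation}
We show that $Y_{r+1}-Y_r$ is the required element. It is not yet known to be bounded, so we work with resolvents.

Let $W$ be another free Brownian motion, and let $\widetilde M=M*W^*(W_t:t\ge0)$. Fix $x_1,\dots,x_d\in\G_r$ and $z_1,\dots,z_d\in\mathbb C\setminus\mathbb R$. For self-adjoint $X\in L^2(\widetilde M)$ put
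$$
f(X)=\tau\big(x_1(z_1-X)^{-1}\cdots x_d(z_d-X)^{-1}\big).
$$
For bounded self-adjoint $H$, the resolvent identity gives
\begin{equation}\label{taylor}
f(X+H)=f(X)+\tau(\ell H)+\sum_\nu\tau(y_\nu Hy_\nu'H)+O(\|H\|^3).
\end{equation}
The sum is finite, and $\ell,y_\nu,y_\nu'$ are fixed polynomials in the $x_j$ and the $(z_j-X)^{-1}$. All implied constants depend only on the $x_j$ and $z_j$. If $H'\in L^2(\widetilde M)$ is self-adjoint, the same identity gives $f(X+H-H')-f(X+H)=-\tau(\ell'H')$. Here $\ell'$ is obtained from $\ell$ by evaluating each resolvent at $X+H$ or $X+H-H'$ instead of at $X$. Resolvents are Lipschitz for $\|\cdot\|_2$, and hence
\begin{equation}\label{drift}
f(X+H-H')-f(X+H)=-\tau(\ell H')+O\big((\|H\|_2+\|H'\|_2)\|H'\|_2\big).
\end{equation}

For $r\le t\le r+1$ let $X_t=Y_t-Y_r+W_{r+1}-W_t$. Given $r\le t<t+\delta\le r+1$, write $\Delta$ for the increment over $[t,t+\delta]$, and take
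$$
X=Y_t-Y_r+W_{r+1}-W_{t+\delta},\qquad H'=\int_t^{t+\delta}\beta_u\,du.
$$
Then $X_t=X+\Delta W$ and $X_{t+\delta}=X+\Delta S-H'$. We have $\|\Delta S\|=\|\Delta W\|=2\sqrt\delta$. By the Cauchy--Schwarz inequality, $\|H'\|_2=o(\sqrt\delta)$ uniformly in $t$. Thus (\ref{taylor}) and (\ref{drift}) give
\begin{align*}
f(X_{t+\delta})-f(X_t)={}&\tau(\ell\,\Delta Y)-\tau(\ell\,\Delta W)\\
&+\sum_\nu\big(\tau(y_\nu\Delta S\,y_\nu'\Delta S)-\tau(y_\nu\Delta W\,y_\nu'\Delta W)\big)+o(\delta).
\end{align*}

Since $\ell\in\G_t\vee W^*(W_u:u\ge0)$, we have $E_M(\ell)\in\G_t$. So the first term vanishes by (\ref{mart}). The increment $\Delta W$ is free from the algebra generated by $\G_r$ and $X$. Hence the second term vanishes, and $\tau(y_\nu\Delta Wy_\nu'\Delta W)=\delta\tau(y_\nu)\tau(y_\nu')$. The elements $y_\nu,y'_\nu$ depend continuously on $(t,\delta)$, including at $\delta=0$, so they range over a $\|\cdot\|_2$-compact set. By Lemma \ref{lem-quad} the remaining sum is $o(\delta)$, uniformly in $t$.

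Summing over finer and finer partitions of $[r,r+1]$, we obtain
$$
f(Y_{r+1}-Y_r)=f(W_{r+1}-W_r).
$$
Taking all $x_j=1$ shows that $Y_{r+1}-Y_r$ has the standard semicircle law, and in particular is bounded. Taking arbitrary $x_j$ shows that it is free from $\G_r$.
\end{proof}

\begin{prop}\label{prop-info}
Let $b_m\in M^{(m-1)}$ satisfy $\sum_m\|b_m\|^2\le1$, and let $\ZZ=P\vee W^*(c_m+b_m:m\ge1)$. Suppose that $N_1,\dots,N_q$ are subalgebras of $M$ with $h(N_i:M)<\infty$, and that each $N_i\cap\ZZ$ contains a uniform element $a_i$. Then
$$
I(N_1\vee\dots\vee N_q)\le1+\sum_{i=1}^qh(N_i:M).
$$
\end{prop}

\begin{proof}
{\it Step 1: a random matrix model.} Represent $P$ by deterministic $n\times n$ matrices. Let $S^{(n)}_t$ be a Hermitian matrix Brownian motion with $\mathbb E\|S_t^{(n)}\|_2^2=t$. Let $c_m^{(n)}$ be complex matrices with density proportional to $\exp(-n^2\|c\|_2^2)$, independent of each other and of $S^{(n)}$. The operator norm of each of these matrices has bounded moments, and exceeds a constant only with exponentially small probability. So, after truncation, they define elements of the tracial ultraproduct $\prod_\omega L^\infty(\Omega,M_n(\mathbb C))$, whose trace is $\lim_\omega\mathbb E\tr$. By Voiculescu's asymptotic freeness theorem \cite{Vo}, they give an embedding of $M$ into this ultraproduct.

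We use two remarks about a bounded sequence $x^{(n)}$ which represents $x\in M$. First, $\tr(x^{(n)})\to\tau(x)$ in probability along $\omega$. Indeed, $M$ is a factor, so $\tau(x)1$ is a limit of convex combinations of unitary conjugates of $x$, and these operations do not change $\tr(x^{(n)})$. Second, if some elements have representatives measurable for given $\sigma$-algebras, then so does every element of the von Neumann algebra they generate.

In particular, $b_m$ has a representative $b_m^{(n)}$ of norm at most $\|b_m\|$ which depends only on $S^{(n)},c_1^{(n)},\dots,c_{m-1}^{(n)}$. Put $\tilde c^{(n)}_m=c_m^{(n)}+b_m^{(n)}$, and let $\Sigma_n$ be the $\sigma$-algebra generated by $\tilde c_1^{(n)},\dots,\tilde c_n^{(n)}$. Every element of $\ZZ$ has a $\Sigma_n$-measurable representative.

{\it Step 2: a change of measure.} Define
$$
\Lambda_n=\exp\Big(-n^2\sum_{m\le n}\big(\|\tilde c_m^{(n)}\|_2^2-\|c_m^{(n)}\|_2^2\big)\Big).
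$$
For a fixed path $S^{(n)}$, the triangular map $(c^{(n)}_m)_{m\le n}\mapsto(\tilde c_m^{(n)})_{m\le n}$ is a bijection which preserves Lebesgue measure. Thus $\Lambda_n$ is a probability density. Under the corresponding measure, $S^{(n)}$ is a Brownian motion {\it independent of} $\Sigma_n$. Under the original measure, $c_m^{(n)}$ is centered and independent of $b_m^{(n)}$, so
\begin{equation}\label{KL}
-\mathbb E\log\Lambda_n=n^2\sum_{m\le n}\mathbb E\|b_m^{(n)}\|_2^2\le n^2.
\end{equation}

{\it Step 3: counting.} By density it suffices to bound $J(p)$ when $p_l=\varphi_l(x,S)$. Here $x=(x^1,\dots,x^q)$, each $x^i$ is a finite tuple of self-adjoint contractions in $N_i$, and $\varphi_l$ is a self-adjoint polynomial in $x$ and finitely many $S_t$ with $t\le t_l$. Let $x^{(n)}$ be self-adjoint contractions representing $x$.

Fix $\varepsilon>0$. By (\ref{entropy}), applied with the uniform element $a_i$, there are $y^i$ and $\mathcal O_i$ such that $\Gamma_n(x^i:y^i;\mathcal O_i)$ is covered by at most $\exp(n^2(h(N_i:M)+\varepsilon))$ balls of radius $\varepsilon$ for large $n$. We may take their centers to be tuples of self-adjoint contractions.

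Represent $a_i$ by $\Sigma_n$-measurable positive contractions $a_i^{(n)}$. Their eigenvalue distributions converge in probability to Lebesgue measure. Diagonalizing, we get $\Sigma_n$-measurable unitaries $O_i^{(n)}$ with
$$
\|O_i^{(n)*}a_i^{(n)}O_i^{(n)}-A_n\|_2\to0
$$
in probability along $\omega$. By the first remark in Step 1, the conjugate $O_i^{(n)*}x^{i,(n)}O_i^{(n)}$ lies in $\Gamma_n(x^i:y^i;\mathcal O_i)$ with probability tending to $1$.

Conjugate the centers of the balls back by $O_i^{(n)}$, and take all combinations over $i$. We obtain $\Sigma_n$-measurable tuples $X_1,\dots,X_{L_n}$ of self-adjoint contractions, with
$$
\log L_n\le n^2\sum_i\big(h(N_i:M)+\varepsilon\big).
$$
If $\nu$ is the random index of the tuple nearest to $x^{(n)}$, then $\lim_\omega\mathbb E\|X_\nu-x^{(n)}\|_2^2\le q\varepsilon^2$.

For a tuple $X$ of matrices put
$$
J_n(X)=\sum_l\Big(\tr\big(\varphi_l(X,S^{(n)})(S^{(n)}_{t_{l+1}}-S^{(n)}_{t_l})\big)-\tfrac12(t_{l+1}-t_l)\|\varphi_l(X,S^{(n)})\|_2^2\Big).
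$$
Then $\lim_\omega\mathbb EJ_n(x^{(n)})=J(p)$. Hence $J(p)\le\lim_\omega\mathbb EJ_n(X_\nu)+C\varepsilon$, where $C$ does not depend on $\varepsilon$.

For a fixed Hermitian matrix $T$, the variable $\tr(T(S^{(n)}_{t'}-S^{(n)}_t))$ is a centered Gaussian of variance $(t'-t)\|T\|_2^2/n^2$. Using Step 2 and integrating out the increments from last to first, we get
$$
\mathbb E\big[\Lambda_n\exp(n^2J_n(X_j))\big]=1
$$
for each fixed $j$. Therefore $\mathbb E[\Lambda_n\exp(n^2J_n(X_\nu))]\le L_n$. By Jensen's inequality and (\ref{KL}),
$$
n^2\,\mathbb EJ_n(X_\nu)\le\log L_n+n^2.
$$
Letting $n\to\omega$ and then $\varepsilon\to0$ completes the proof.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm-free}}

(i) An amenable subalgebra of $M$ is contained in a diffuse amenable one. So we may assume that every $N_i$ is diffuse, with $h(N_i:M)<\infty$. Choose uniform elements $a_i\in N_i$ and apply Lemma \ref{lem-hide}. After conjugating each $N_i$ by a unitary, we may assume that $a_i\in\ZZ$.

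Put $\G^q_t=N_1\vee\dots\vee N_q\vee W^*(S_r:r\le t)$. By Propositions \ref{prop-info} and \ref{prop-innov}, there is a Haar unitary $u_q\in\G^q_q$ which is free from $\G^q_{q-1}$. Since $N_q\subset\G^q_{q-1}$, the algebra $u_qN_qu_q^*$ is free from $\G^q_{q-1}$. The latter contains $u_jN_ju_j^*$ for every $j<q$. By induction the algebras $u_qN_qu_q^*$ are freely independent.

(ii) Apply (i) to the sequence consisting of the given algebra, followed by infinitely many copies of $W^*(a_0)$. Then conjugate the whole family by $u_1^*$. \qed

\section{The Complementation Problem}

It suffices to prove Theorem \ref{thm-counter} for $M=L(\F_\infty)$. Write $M=W^*(s_1,s_2,\dots)$ with free semicircular generators, and put $M_l=W^*(s_1,\dots,s_l)$. A subalgebra is {\it local} if it is contained in some $M_l$.

On an $M$-bimodule we write $\Ad(u)\xi=u\xi u^*$. For a finite dimensional subalgebra $\E$, we denote by $\Pi(\E)$ the orthogonal projection onto the $\E$-central vectors. It is the average of $\Ad(u)$ over the unitary group of $\E$.

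We need two lemmas. The second part of the first one is in the spirit of \cite{Oz}.

\begin{lem}\label{lem-fresh}
Let $\E\subset M_l$ be finite dimensional.

(i) For every $r\geq 1$, the algebra $\E'\cap M_{l+r}$ contains $r$ free semicircular elements.

(ii) For every $L\ge2$, there is a unitary $d\in\E'\cap M_{l+1}$ with $d^L=1$ and with the following property. If $N\subset M$ is amenable, $d\in N$, $x\in M_l$ and $E_\E(x)=0$, then $\|E_N(x)\|_2^2\le2L^{-1/2}\|x\|^2$.
\end{lem}

\begin{proof}
Let $e^\alpha_{ij}$ be matrix units for the simple summands of $\E$, and put
$$
t_m=\sum_\alpha\tau(e^\alpha_{11})^{-1/2}\sum_ie^\alpha_{i1}s_{l+m}e^\alpha_{1i}.
$$
These elements commute with $\E$. They form an $M_l$-valued semicircular system, with covariance $E_{M_l}(t_mxt_{m'})=\delta_{m,m'}E_\E(x)$. Hence \cite{Sh1} the algebras $M_l$ and $\E\vee W^*(t_m)=\E\otimes W^*(t_m)$, $m\geq 1$, are free with amalgamation over $\E$, and each $t_m$ is standard semicircular. This gives (i).

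For (ii), choose a unitary $d\in W^*(t_1)$ with $d^L=1$ and $\tau(d^j)=0$ for $0<j<L$. The algebras $d^jM_ld^{-j}$, $0\le j<L$, are free over $\E$. On the $L^2$-space of their amalgamated free product, let $q_j$ be the projection onto the reduced words which begin in the $j$-th algebra. The $q_j$ are mutually orthogonal, and $x_j=d^jxd^{-j}$ satisfies $x_j=q_jx_j+(1-q_j)x_jq_j$. Consequently, for any operators $y_j$,
$$
\Big\|\sum_jx_j\otimes y_j\Big\|_{\min}\le2\sqrt L\,\|x\|\max_j\|y_j\|.
$$
Since $N$ is amenable, it is semidiscrete \cite{Co}. So $a\otimes b^{\rm op}\mapsto\tau(E_N(a)b)$ is a state on $M\otimes_{\min}N^{\rm op}$. Apply this state to the sum above, with $y_j=(d^jE_N(x)^*d^{-j})^{\rm op}$. Each term contributes $\|E_N(x)\|_2^2$, and the estimate follows.
\end{proof}

The next lemma lets a matrix algebra be averaged by fewer unitaries than its size. It uses the powering construction of \cite{AGHP}. Put
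$$
\varepsilon_k=(4k+8)2^{-k},\qquad\text{so that}\qquad\sum_{k\ge10}\varepsilon_k<\tfrac18.
$$

\begin{lem}\label{lem-pauli}
Let $\mathbb F$ be the field with $2^k$ elements, and let $\K$ be the algebra of complex matrices of size $4^{k+2}$. There are unitaries $g_j\in\K$, $j\in\mathbb F^2$, such that

(i) on every $\K$-bimodule, $\big\|4^{-k}\sum_j\Ad(g_j)-\Pi(\K)\big\|\le\varepsilon_k$;

(ii) for each nonzero $s\in\mathbb F^2$, the set $\mathbb F^2$ splits into two halves of equal size such that $g_{i+s}^*g_i\perp g_{j+s}^*g_j$ whenever $i$ and $j$ lie in different halves.
\end{lem}

\begin{proof}
The tensor products of Pauli matrices form an orthonormal basis $\{g(\gamma)\}$ of $\K$. It is indexed by $\Gamma=(\mathbb Z/2)^{4k+8}$, and $g(\gamma)g(\gamma')\in\mathbb Tg(\gamma+\gamma')$. Thus $\gamma\mapsto\Ad(g(\gamma))$ is a representation of $\Gamma$ on any bimodule, and its invariant vectors are the $\K$-central ones. Let $\operatorname{Tr}:\mathbb F\to\mathbb Z/2$ be the field trace. For $j=(x,y)$ put
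$$
\gamma(j)=\big(\operatorname{Tr}(x^iy)\big)_{i=1}^{4k+8},\qquad g_j=g(\gamma(j)).
$$
Consider the character of $\Gamma$ given by a nonzero vector $(\chi_i)$. Its average over the $\gamma(j)$ equals the proportion of $x\in\mathbb F$ with $\sum_i\chi_ix^i=0$. This is at most $\varepsilon_k$, which proves (i).

If $s=(s',s'')\neq 0$, the first coordinate of $\gamma(j+s)-\gamma(j)$ is $\operatorname{Tr}(xs''+s'y+s's'')$. It takes each of its two values on half of $\mathbb F^2$, which proves (ii).
\end{proof}

\noindent{\bf The construction.} For $k\ge10$ we define a finite dimensional abelian algebra $\D_k^-$ and a matrix algebra $\K_k$ of size $4^{k+1}$. They are local and commute with each other. Start with $\D_{10}^-=\mathbb C$ and any local $\K_{10}$. Given these algebras at stage $k$, put $\E_k^-=\D_k^-\vee\K_k$ and perform two steps.

{\it Refining.} Choose $l\ge k$ with $\E_k^-\subset M_l$. Let $d_k$ be given by Lemma \ref{lem-fresh}(ii) for $\E_k^-$, with $L=k$. Put
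$$
\D_k=\D_k^-\vee W^*(d_k),\qquad\E_k=\D_k\vee\K_k.
$$

{\it Twisting.} By Lemma \ref{lem-fresh}(i), the commutant of $\E_k$ contains a local $\rm II_1$ factor. So it contains a local matrix algebra $\K_k^+$ of size $4^{k+2}$. By the same lemma, there are three free Haar unitaries which generate a local algebra commuting with $\E_k\vee\K_k^+$. List these three unitaries together with $1$ as $y_{k,t}$, $t\in(\mathbb Z/2)^2$, where $y_{k,0}=1$.

Let $g_j\in\K_k^+$ be given by Lemma \ref{lem-pauli}. The additive group $X_k=\mathbb F^2\times(\mathbb Z/2)^2$ has $4^{k+1}$ elements, so we may use it to index matrix units $e_{ij}$ of $\K_k$. Define
$$
w_j=g_{j'}\,y_{k,t}\quad\text{for } j=(j',t)\in X_k,\qquad v_k=\sum_{j\in X_k}e_{jj}w_j.
$$
The unitary $v_k$ commutes with $\D_k$. Let $\mathcal C_k\subset\K_k$ be the abelian algebra spanned by the translations $r_s=\sum_je_{j+s,j}$, $s\in X_k$. We finish the stage by setting
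$$
\D_{k+1}^-=\D_k\vee v_k\mathcal C_kv_k^*,\qquad\K_{k+1}=v_k\K_k^+v_k^*.
$$
Thus
\begin{equation}\label{next}
\E_{k+1}^-=v_k(\D_k\vee\mathcal C_k\vee\K_k^+)v_k^*.
\end{equation}
The algebras $\D_k$ increase, and we let $\A=\bigvee_k\D_k$.

\begin{prop}\label{prop-max}
The abelian algebra $\A$ is maximal amenable in $M$.
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{angle}
\|E_{\E_{k+1}^-}(z)\|_2^2\le\tfrac12\|z\|_2^2\qquad(z\in\E_k,\ z\perp\D_k).
\end{equation}
Put $m=|X_k|$. Write $z=\sum_{i,j}z_{ij}e_{ij}$ with $z_{ij}\in\D_k$ and $\sum_jz_{jj}=0$. The algebras $\D_k$, $\K_k$, $\K_k^+$ and $W^*(y_{k,t}:t\ne0)$ commute, and the last three are factors. So together they generate their tensor product, with the product trace. The expectation of $v_k^*zv_k=\sum z_{ij}e_{ij}w_i^*w_j$ onto $\D_k\vee\mathcal C_k\vee\K_k^+$ is the orthogonal sum $\sum_sr_sz_s$, where
$$
z_s=\frac1m\sum_jz_{j+s,j}\,E_{\K_k^+}(w_{j+s}^*w_j).
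$$
We have $z_0=0$. If the $(\mathbb Z/2)^2$-component of $s$ is nonzero, then $z_s=0$, because $\tau(y_{k,t}^*y_{k,t'})=0$ for $t\ne t'$. For the remaining $s$, Lemma \ref{lem-pauli}(ii) splits the sum defining $z_s$ into two orthogonal sums of $m/2$ terms each. Applying the Cauchy--Schwarz inequality to both gives
$$
\|z_s\|_2^2\le\frac1{2m}\sum_j\|z_{j+s,j}\|_2^2.
$$
Summing over $s$ and using (\ref{next}), we get (\ref{angle}).

Now let $N\supset\A$ be amenable, and let $x\in N$ be orthogonal to $\A$. Fix $x'$ in some $M_l$. For large $k$, Lemma \ref{lem-fresh}(ii) and the choice of $d_k\in N$ give
$$
\|E_N(x'-E_{\E_k^-}(x'))\|_2^2\le8k^{-1/2}\|x'\|^2.
$$
Therefore
$$
\langle x-E_{\E_k^-}(x),x'\rangle=\langle x,E_N(x'-E_{\E_k^-}(x'))\rangle\to0.
$$
Such $x'$ are dense in $L^2(M)$, so the left side tends to $0$ for $x'=x$ as well. This means that $E_{\E_k^-}(x)\to x$ in $\|\cdot\|_2$, and hence also $E_{\E_k}(x)\to x$. Applying (\ref{angle}) to $z=E_{\E_k}(x)$ and passing to the limit gives $\|x\|_2^2\le\frac12\|x\|_2^2$. Thus $x=0$, and $N=\A$.
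\end{proof}

The next proposition is the rigidity property for which $\A$ was designed. A vector which is $\A$-central and has a sizable $\K_{10}$-central part must have a sizable $\K_k$-central part for every $k$.

\begin{prop}\label{prop-rigid}
Let $\xi$ be an $\A$-central unit vector in an $M$-bimodule, with $\|\Pi(\K_{10})\xi\|>1/8$. Put
$$
\eta_k=\Pi(\E_k\vee\K_k^+)\Ad(v_k^*)\xi.
$$
Then $\lim_k\|\eta_k\|>0$, and $\|\Ad(y_{k,t})\eta_k-\eta_k\|\to0$ for every $t$.
\end{prop}

\begin{proof}
Let $\theta_k=\|\Pi(\E_k)\xi\|$. Since $d_k$ commutes with $\xi$ and with $\E_k^-$, we also have $\theta_k=\|\Pi(\E_k^-)\xi\|$. In particular $\theta_{10}>1/8$.

Fix $k$. The vector $\xi'=\Ad(v_k^*)\xi$ is central for $\D_k\vee\mathcal C_k$. For a vector $\zeta$ and $j\in X_k$, write $\zeta_{(j)}=\sum_ie_{ij}\zeta e_{ji}$. Then $\Pi(\K_k)\zeta$ is the average of the $\zeta_{(j)}$. Since $\xi'$ commutes with the translations $r_s$, the vector $\xi'_{(j)}$ does not depend on $j$. So it equals $\Pi(\K_k)\xi'=\Pi(\E_k)\xi'$. Since $e_{ij}v_k=w_je_{ij}$, we also have $\xi_{(j)}=\Ad(w_j)\xi'_{(j)}$. Averaging over $j$ gives
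$$
\Pi(\E_k)\xi=T_k\Big(4^{-k}\sum_{j'\in\mathbb F^2}\Ad(g_{j'})\Big)\Pi(\E_k)\xi',\qquad T_k=\frac14\sum_t\Ad(y_{k,t}).
$$
By Lemma \ref{lem-pauli}(i), the right side is within $\varepsilon_k$ of $T_k\eta_k$. On the other hand, (\ref{next}) gives
$$
\|\eta_k\|\le\|\Pi(\D_k\vee\mathcal C_k\vee\K_k^+)\xi'\|=\|\Pi(\E_{k+1}^-)\xi\|=\theta_{k+1}.
$$
We have shown that
$$
\theta_k-\varepsilon_k\le\|T_k\eta_k\|\le\|\eta_k\|\le\theta_{k+1}.
$$
The sequence $\theta_k+\sum_{10\le j<k}\varepsilon_j$ is therefore nondecreasing and bounded. So $\theta_k$ converges to some $\theta\ge\theta_{10}-1/8>0$, and both $\|\eta_k\|$ and $\|T_k\eta_k\|$ converge to $\theta$. Now $T_k\eta_k$ is the average of four vectors of norm $\|\eta_k\|$, one of which is $\eta_k$. By the parallelogram law, their mutual distances tend to $0$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm-counter}}

Part (i) is Proposition \ref{prop-max}. For (ii), if $M=\A*Q$, then $M$ embeds into $\A*M\simeq\A*L(\F_\infty)$ with $\A$ going to the first factor. So it suffices to prove the second assertion. Suppose that
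$$
M\subset\mathcal N=B*W^*(x_1,x_2,\dots),\qquad\A\subset B,
$$
where $B$ is amenable and the $x_j$ are free semicircular elements.

Let $\widetilde{\mathcal N}=\mathcal N*W^*(x_1',x_2',\dots)$, with a second free semicircular family. Following \cite{Po3}, define automorphisms of $\widetilde{\mathcal N}$ which fix $B$ pointwise by
\begin{gather*}
\alpha_\rho(x_j)=x_j\cos\rho+x_j'\sin\rho,\qquad\alpha_\rho(x_j')=-x_j\sin\rho+x_j'\cos\rho,\\
\beta(x_j)=x_j,\qquad\beta(x_j')=-x_j'.
\end{gather*}
Then $\beta\alpha_\rho=\alpha_{-\rho}\beta$, and $\beta$ fixes $\mathcal N$. Let $H_\rho$ be $L^2(\widetilde{\mathcal N})$, with the $\mathcal N$-bimodule structure $a\cdot\zeta\cdot b=\alpha_\rho(a)\zeta b$.

The bimodule $H_0\ominus L^2(\mathcal N)$ is a multiple of the coarse bimodule. Moreover, $\widetilde{\mathcal N}=\alpha_{\pi/2}(\mathcal N)*_B\mathcal N$. So $H_{\pi/2}$ has the form $L^2(\mathcal N)\otimes_BK\otimes_BL^2(\mathcal N)$ for a $B$-bimodule $K$. Since $B$ is amenable, it is weakly contained in the coarse bimodule. On either of these two bimodules, three free Haar unitaries of $\mathcal N$ act through $\Ad$ by a representation of $\F_3$ which is weakly contained in the regular one. As $\F_3$ is not amenable, there is a constant $\kappa$, independent of $k$, such that
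\begin{equation}\label{gap}
\|\zeta\|\le\kappa\max_t\|\Ad(y_{k,t})\zeta-\zeta\|\qquad\text{for }\zeta\in H_0\ominus L^2(\mathcal N)\text{ or }\zeta\in H_{\pi/2}.
\end{equation}

The vector $1\in H_\rho$ is $\A$-central. Choose $\rho=2^{-j}\pi/2$ so small that $\|\Pi(\K_{10})1\|>1/8$ in $H_\rho$, and apply Proposition \ref{prop-rigid}. The vectors $\eta_k$ are averages of unitaries of $\widetilde{\mathcal N}$. So they define a nonzero element $\eta$ of the ultrapower $\widetilde{\mathcal N}^\omega$. With $Y_t=(y_{k,t})_k\in\mathcal N^\omega$, we have
\begin{equation}\label{inter}
\alpha_\rho(Y_t)\,\eta=\eta\,Y_t\qquad\text{for all }t.
\end{equation}
Hence $\eta^*\eta$ commutes with the $Y_t$. By (\ref{gap}) it belongs to $\mathcal N^\omega$, and so it is fixed by $\beta$. Put $\eta'=\alpha_\rho(\eta\beta(\eta)^*)$. Then
$$
\|\eta'\|_2^2=\tau\big(\eta^*\eta\,\beta(\eta^*\eta)\big)=\|\eta^*\eta\|_2^2>0.
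$$
Applying $\beta$ to (\ref{inter}) and taking adjoints gives $Y_t\beta(\eta)^*=\beta(\eta)^*\alpha_{-\rho}(Y_t)$. It follows that $\alpha_{2\rho}(Y_t)\eta'=\eta'Y_t$. After $j$ such doublings we obtain a nonzero solution of (\ref{inter}) with $\rho=\pi/2$. This contradicts (\ref{gap}). \qed
\bigskip

\noindent{\bf Proof of Corollary \ref{cor-dual}}

Write $G=\F_n$ and $\pi=\lambda|_p$. Then $\pi(G)'=p\lambda(G)'p\simeq L(\F_\infty)$ by \cite{OAI}. We first justify the remark made before the corollary. The vector $\xi_0=p\chi_e$ implements a multiple of the trace on $\pi(G)'$, so its orbit under a regular representation is orthogonal. Every complete frame vector for $\pi$ is $T\xi_0$ for an invertible $T\in\pi(G)''$ \cite[Lemma 2.5]{DHL}, so its orbit is a Riesz sequence.

(i) If $\sigma$ is regular and $\Lambda$ is amenable, then $\sigma(\Lambda)''\simeq L(\Lambda)$ is amenable. Theorem \ref{thm-free}(ii) gives infinitely many free Haar unitaries which are free from it. They define the required extension.

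(ii) Let $u$ be a Haar unitary which generates the subalgebra $\A\subset\pi(G)'$ of Theorem \ref{thm-counter}. Let $(\pi,\sigma)$ be a dual pair. Since $\sigma$ has a Riesz orbit, it contains the regular representation. Since $\sigma(G)''$ is a factor, the map $\sigma(g)\mapsto\lambda(g)$ extends to an isomorphism of $\pi(G)'$ onto $L(G)$. So $W^*(\sigma(g_1))$ is freely complemented, and $\sigma(g_1)\ne u$. \qed

\begin{rem}
Theorem \ref{thm-counter} shows that the maximal amenable abelian subalgebras of $L(\F_n)$ are not all conjugate under automorphisms. The obstruction depends on the ambient factor. By Theorem \ref{thm-free}, the same algebra $\A$ is freely complemented in a subfactor $\A*L(\F_\infty)\subset L(\F_n)$, and this subfactor is again isomorphic to $L(\F_\infty)$.
\end{rem}

\begin{rem}
Embeddability of $P$ was used only in Proposition \ref{prop-info}. We do not know whether it can be removed from Theorem \ref{thm-free} for amenable subalgebras. We also do not know whether every amenable subalgebra of $L(\F_n)$ is contained in a proper freely complemented subalgebra.
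\end{rem}

\begin{thebibliography}{99}

\bibitem{AGHP} N. Alon, O. Goldreich, J. H{\aa}stad and R. Peralta, Simple constructions of almost $k$-wise independent random variables, Random Structures Algorithms 3 (1992), 289--304.

\bibitem{BC} S. Belinschi and M. Capitaine, Strong convergence of tensor products of independent G.U.E. matrices, arXiv:2205.07695.

\bibitem{BCG} P. Biane, M. Capitaine and A. Guionnet, Large deviation bounds for matrix Brownian motion, Invent. Math. 152 (2003), 433--459.

\bibitem{BoC} C. Bordenave and B. Collins, Norm of matrix-valued polynomials in random unitaries and permutations, arXiv:2304.05714.

\bibitem{BDH} N. Boschert, E. Davis and P. Hiatt, A class of freely complemented von Neumann subalgebras of $L\mathbb F_n$, preprint, 2024.

\bibitem{Co} A. Connes, Classification of injective factors, Ann. of Math. 104 (1976), 73--115.

\bibitem{DHL} D. Dutkay, D. Han and D. Larson, A duality principle for groups, J. Funct. Anal. 257 (2009), 1133--1143.

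\bibitem{Fo} H. F\"ollmer, An entropy approach to the time reversal of diffusion processes, Lecture Notes in Control and Inform. Sci. 69, Springer, 1985, 156--163.

\bibitem{FKK} M. Fujisaki, G. Kallianpur and H. Kunita, Stochastic differential equations for the non linear filtering problem, Osaka J. Math. 9 (1972), 19--40.

\bibitem{Ha1} B. Hayes, $1$-bounded entropy and regularity problems in von Neumann algebras, Int. Math. Res. Not. (2018), 57--137.

\bibitem{Ha2} B. Hayes, A random matrix approach to the Peterson--Thom conjecture, Indiana Univ. Math. J. 71 (2022), 1243--1297.

\bibitem{HJKE} B. Hayes, D. Jekel and S. Kunnawalkam Elayavalli, Consequences of the random matrix solution to the Peterson--Thom conjecture, Anal. PDE 18 (2025).

\bibitem{HJNS} B. Hayes, D. Jekel, B. Nelson and T. Sinclair, A random matrix approach to absorption in free products, Int. Math. Res. Not. (2021), 1919--1979.

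\bibitem{Ju} K. Jung, Strongly $1$-bounded von Neumann algebras, Geom. Funct. Anal. 17 (2007), 1180--1200.

\bibitem{OAI} OpenAI, An isomorphism of the free group factors, preprint, September 23, 2026, github.com/openai/math.

\bibitem{Or} D. Ornstein, Factors of Bernoulli shifts, Israel J. Math. 21 (1975), 145--153.

\bibitem{Oz} N. Ozawa, A remark on amenable von Neumann subalgebras in a tracial free product, Proc. Japan Acad. Ser. A 91 (2015), 104.

\bibitem{Po1} S. Popa, Maximal injective subalgebras in factors associated with free groups, Adv. Math. 50 (1983), 27--48.

\bibitem{Po2} S. Popa, Free-independent sequences in type $\rm II_1$ factors and related problems, Ast\'erisque 232 (1995), 187--202.

\bibitem{Po3} S. Popa, On Ozawa's property for free group factors, Int. Math. Res. Not. (2007), rnm036.

\bibitem{Po4} S. Popa, The free group factors conundrum, lecture slides, UCLA, November 2024.

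\bibitem{Sh1} D. Shlyakhtenko, $A$-valued semicircular systems, J. Funct. Anal. 166 (1999), 1--47.

\bibitem{Sh2} D. Shlyakhtenko, On the $\rm II_1$ factors of Fuchsian groups, arXiv:2609.11074.

\bibitem{Sh3} D. Shlyakhtenko, On the isomorphism of semicircular algebras, arXiv:2610.19590.

\bibitem{Vo} D. Voiculescu, A strengthened asymptotic freeness result for random matrices with applications to free entropy, Int. Math. Res. Not. (1998), 41--63.

\end{thebibliography}
\end{document}
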